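\documentclass[leqno,twoside]{article}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{On the smallest discrepancy of a dilated sequence}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
Let $(a_k)_{k\geq1}$ be any non-decreasing unbounded sequence of reals, and let $M_N$ be the largest number of its first $N$ terms between two consecutive powers of~$2$. We construct a real number $x$ for which the discrepancy of $(a_kx \bmod 1)_{k\geq1}$ satisfies $ND_N\leq M_N(\log a_N)^{1/3+o(1)}$, and we prove that the exponent $1/3$ is optimal. No gap condition or arithmetic hypothesis is needed, and one $x$ serves countably many sequences at once. For sequences of regular and fast enough growth, this passes the square-root barrier $D_N\approx N^{-1/2}$ by a power of~$N$. We also show that the barrier cannot always be passed: there is a sequence of distinct integers, growing regularly with $\log a_N\asymp\sqrt N$, every dilation of which has discrepancy at least $N^{-1/2-o(1)}$ infinitely often.
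\end{abstract}

\section{Introduction and statement of results}

Write $\{y\}$ for the fractional part of a real number $y$. Given a sequence $(y_k)_{k\geq1}$ of reals, its discrepancy modulo one is
\[
D_N((y_k))=\sup_J\left|\frac1N\,\#\{k\leq N:\ \{y_k\}\in J\}-|J|\right|,
\]
where $J$ runs through the subintervals of $[0,1)$. In this paper $(a_k)_{k\geq1}$ always denotes a non-decreasing unbounded sequence of reals greater than or equal to~$1$, and we ask how small $D_N((a_kx))$ can be made by a good choice of $x$. For $a_k=b^k$ this asks how quickly a number can converge to normality in base $b$.

We call an interval $[2^t,2^{t+1})$, with $t$ an integer, an \emph{octave}, and we let $M_N$ be the largest number of terms among $a_1,\dots,a_N$ that lie in one octave. Our first result applies to every sequence.

\begin{theorem}\label{th:upper}
For every countable collection of sequences there is a real number $x$ such that, for each sequence $(a_k)$ in the collection and all sufficiently large $N$,
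\[
D_N((a_kx))\leq C\,\frac{M_N}{N}\,(\log a_N)^{1/3}(\log\log a_N)^6 .
\]
The constant $C$ is absolute, and the set of such $x$ has Hausdorff dimension~$1$.
\end{theorem}

Say that a sequence is \emph{regular of type} $\alpha\geq0$ if, for some $c>0$ and all large $t$, it has $\OO(t^\alpha)$ terms in $[2^t,2^{t+1})$ and at least $c\,t^{1+\alpha}$ terms below $2^t$. Then $N\asymp(\log a_N)^{1+\alpha}$. Geometric progressions have type $0$, and the integers $2^i3^j$ have type $1$. For regular sequences Theorem~\ref{th:upper} reads
\begin{equation}\label{eq:regular}
D_N((a_kx))=\OO\big((\log a_N)^{-2/3}(\log\log a_N)^6\big).
\end{equation}
The second result shows that the exponent cannot be improved.

\begin{theorem}\label{th:lower}
Let $\alpha>0$ and $\gamma=\max\{2/3,\,1-\alpha/2\}$. There is a regular sequence of integers of type $\alpha$ such that, for every real $x$,
\[
D_N((a_kx))\geq(\log a_N)^{-\gamma}\exp\big(-C_\alpha\sqrt{\log\log a_N}\big)
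\]
for infinitely many $N$. In particular, the exponent $2/3$ in \eqref{eq:regular} is optimal for every type $\alpha\geq2/3$, and the exponent $1/3$ in Theorem~\ref{th:upper} is optimal.
\end{theorem}

The sequence in Theorem~\ref{th:lower} has repeated terms. It can be replaced by a strictly increasing sequence of reals. For distinct integers we prove the following.

\begin{theorem}\label{th:barrier}
There is a strictly increasing sequence of integers, regular of type~$1$, such that for every real $x$,
\[
D_N((a_kx))\geq\frac{\exp\big(-C\sqrt{\log N}\big)}{\sqrt N}
\]
for infinitely many $N$.
\end{theorem}

The exponent $1/2$ here is also optimal, since Baker~\cite{Baker} proved that for any sequence of distinct integers $D_N((a_kx))=\OO(N^{-1/2}(\log N)^{3/2+\varepsilon})$ for almost all $x$.

For lacunary sequences the behaviour of almost all $x$ is well understood. Philipp~\cite{Philipp} showed that the discrepancy obeys a law of the iterated logarithm, and Fukuyama~\cite{Fukuyama} found the constant for geometric progressions. Levin~\cite{Levin1979} constructed a number with discrepancy $\OO(N^{-1/2}(\log N)^3)$ in countably many real bases. Aistleitner, Becher, Scheerer and Slaman~\cite{ABSS} went below the almost sure order, by constructing an absolutely normal number with discrepancy $\OO(N^{-1/2})$ in every integer base. They described the order $N^{-1/2}$ as a barrier for probabilistic constructions, and this remark is the starting point of the present work.

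Our results show that the barrier can be passed for reasons of growth alone, but only when the growth is fast enough. By \eqref{eq:regular}, it is passed by a power of $N$, simultaneously, for any countably many regular sequences of type $\alpha<1/3$. As a special case, there is an absolutely normal number with discrepancy $\OO(N^{-2/3}(\log N)^6)$ in every base. On the other hand, no power saving is possible in general at type $1/2$, by Theorem~\ref{th:lower}, nor at type $1$ for distinct integers, by Theorem~\ref{th:barrier}. An obstruction valid for all $x$ is classical for the squares~\cite{HL}, whose first $N$ terms occupy only $\OO(\log N)$ octaves. In Theorem~\ref{th:barrier} they occupy about $\sqrt N$ octaves, so that about $\sqrt N$ binary digits of $x$ are available, and still no choice of these digits helps.

To prove Theorem~\ref{th:upper} we draw the binary digits of $x$ one at a time. Each digit adds or subtracts a vector to a list of Weyl sums, and we bias it slightly against the error accumulated so far. This is a version of the self-balancing walk of Alweiss, Liu and Sawhney~\cite{ALS}. Related uses of feedback appear in online thinning~\cite{DFGR} and, for a single lacunary series, in the work of Kahane, Weiss and Weiss~\cite{KWW}.

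The analysis in~\cite{ALS} needs the vectors to be fixed in advance. Ours depend on all earlier digits, and for vectors depending arbitrarily on the past nothing better than square-root growth is possible~\cite{Spencer}. The main step of the proof is to deal with this dependence. By random sampling, in the spirit of Maurey's empirical method~\cite{Pisier}, we write the feedback as an average of feedbacks that each involve few of the numbers $a_kx$. These few numbers are essentially independent of all but a small set of digits.

The lower bounds rest on the identity
\[
|z_1+\dots+z_\ell|^2-\ell=2\operatorname{Re}\sum_{j<i}z_i\overline{z_j}\qquad(|z_i|=1),
\]
by which the linear and the quadratic sum cannot both be small. We build a sequence whose first two Weyl sums are multiples of these two sums.

Theorem~\ref{th:upper} is optimal as a statement about all sequences, and particular sequences do much better. For a fixed integer base $b$, Levin~\cite{Levin1999} obtained $D_N((b^kx))=\OO((\log N)^2/N)$. We do not settle the questions of Korobov and Bugeaud, recorded in~\cite{ABSS}, on the exact optimal order for normal and absolutely normal numbers. Two further questions are left open by our results.
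\begin{itemize}
\item Is $1-\alpha/2$ the true exponent for $0\leq\alpha<2/3$? If so, the square-root barrier could always be passed exactly when $\alpha<1/2$. We only place this threshold between $1/3$ and $1/2$.
\item What is the corresponding threshold for sequences of distinct integers? It lies between $1/3$ and $1$.
\end{itemize}

\section{Definitions and lemmas}\label{sec:defs}

We write $e(y)=e^{2\pi iy}$ and $\TT=\R/\mathbb Z$, and $\|y\|$ is the distance from $y$ to the nearest integer. For $x\in[0,1)$ put $\epsilon_j=1$ or $\epsilon_j=-1$ according as the $j$-th binary digit of $x$ is $1$ or $0$. Let $\G_j$ be the $\sigma$-algebra generated by the first $j$ digits. For a function $F$, let $[F]_j(x)$ be its Lebesgue average over the binary interval of length $2^{-j}$ that contains $x$. A digit is \emph{fair} for a probability measure if it takes each value with probability $1/2$, given the earlier digits.

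Throughout Sections~\ref{sec:defs}--\ref{sec:upper}, $\nu$ is an integer larger than a suitable absolute constant, $T=2^\nu$, and all implied constants are absolute.

The first lemma is a standard counting argument.

\begin{lemma}\label{lem:octaves}
Let $\xi_1,\dots,\xi_r$ be reals and let $Q$ be a positive integer. The numbers $\sum m_i\xi_i$, with integers $|m_i|\leq Q$, meet at most $2r\log_2(6TQ+1)$ of the octaves contained in $[1,2^{3T})$.
\end{lemma}

\begin{proof}
Keep at least half of the octaves that are met, no two of them adjacent, and pick one of the numbers in each. Suppose $s$ numbers are picked. Each is more than twice the preceding one, so their $2^s$ subset sums are distinct. These sums are integer combinations of the $\xi_i$ with coefficients at most $3TQ$ in absolute value. Hence $2^s\leq(6TQ+1)^r$.
\end{proof}

It follows that only few digits, when they are revealed, change the conditional distribution of $(\xi_1x,\dots,\xi_rx)$.

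\begin{lemma}\label{lem:decouple}
Let $\xi_1,\dots,\xi_r$ be reals, where $r\leq T$, and put $\omega(x)=(\xi_1x,\dots,\xi_rx)\in\TT^r$. There is a set $P$ of $\OO(r\nu^2)$ integers in $(T,2T]$ with the following property. Let $\mu'$ be any probability measure for which the digits with index in $P$, and those with index greater than $2T$, are fair. Let $f:\TT^r\to\R$ be bounded by $T^{63}$ and $T^{63}$-Lipschitz in each variable. Then, for every $t\in(T,2T]\setminus P$,
\[
\big|\E_{\mu'}(f(\omega)\mid\G_t)-\E_{\mu'}(f(\omega)\mid\G_{t-1})\big|\leq 1/T .
\]
\end{lemma}

\begin{proof}
Set $Q=T^{132}$ and $\ell=66\nu$. Let $P$ consist of those $t\in(T,2T]$ for which some $\sum m_i\xi_i$ with $|m_i|\leq Q$ lies in $[2^{t-\ell},2^{t+\ell}]$. By Lemma~\ref{lem:octaves}, $\#P=\OO(r\nu^2)$.

Take the Fej\'er mean of $f$ of order $Q$ in each variable, and substitute $\omega(x)$. This gives a trigonometric polynomial $g$ on $\R$, bounded by $T^{63}$, whose frequencies are of the form above, and
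\[
|g(x)-f(\omega(x))|=\OO(rT^{63}Q^{-1/2})=\OO(T^{-2}).
\]

Let $t\in(T,2T]\setminus P$. Then $g=g_0+g_1$, where the frequencies of $g_0$ are smaller than $2^{t-\ell}$ and those of $g_1$ are larger than $2^{t+\ell}$, in absolute value. Since $g_0$ is the convolution of $g$ with a de la Vall\'ee Poussin kernel, both parts are $\OO(T^{63})$ on $\R$. Bernstein's inequality gives $g_0'=\OO(2^{t-\ell}T^{63})$, and by Bohr's inequality $g_1$ has a primitive that is $\OO(2^{-t-\ell}T^{63})$. Therefore
\begin{equation}\label{eq:flat}
[g]_t-[g]_{t-1}=\OO(2^{-\ell}T^{63})=\OO(T^{-3}).
\end{equation}

The digits beyond $2T$ are fair, so for $T\leq t\leq2T$ we have
\[
\E_{\mu'}(g\mid\G_t)=[g]_t+\sum_{t<s\leq2T}\E_{\mu'}\big([g]_s-[g]_{s-1}\mid\G_t\big).
\]
The terms with $s\in P$ vanish, because these digits are fair, and the others are bounded by \eqref{eq:flat}. Thus $\E_{\mu'}(g\mid\G_t)=[g]_t+\OO(T^{-2})$, and another use of \eqref{eq:flat} finishes the proof.
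\end{proof}

We now describe stage $\nu$ of the construction. The first $T$ digits of $x$ are given, and the stage draws the digits with indices in $(T,2T]$. Put $L=3\nu$. The input is a finite list of reals $a_k$ with
\begin{equation}\label{eq:range}
T+L+1\leq\log_2a_k<2T-L .
\end{equation}
Each $a_k$ has a weight $p_k\geq0$ and belongs to a class $i(k)$. We assume that the total weight in each octave is at most $1$, and that there are at most $T^2$ classes.

Let $\mathcal H$ be the orthogonal sum of one copy of $\mathbb C^T$ for each class, regarded as a real Euclidean space. Put $\kappa=\sum_{h\leq T}1/h$, and let $\Phi_i(y)$ be the unit vector
\[
\big((\kappa h)^{-1/2}e(hy)\big)_{1\leq h\leq T}
\]
in the $i$-th copy. The map $\Phi_i$ is $2\pi T$-Lipschitz. For $z\in\mathcal H$ let $|z|$ be the Euclidean norm, and put
\[
|z|_*=\sup_{i,y}|\ip{z}{\Phi_i(y)}|.
\]
We write $u\otimes u$ for the operator $z\mapsto\ip zu u$.

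Let $F_k(x)=\Phi_{i(k)}(a_kx)$. Then $[F_k]_j-[F_k]_{j-1}=\epsilon_jv_{j,k}$, where
\begin{equation}\label{eq:v}
v_{j,k}=\frac12\int_0^1\Big(F_k\big(x'+2^{-j}(1+y)\big)-F_k\big(x'+2^{-j}y\big)\Big)\,dy
\end{equation}
and $x'=x-2^{1-j}\{2^{j-1}x\}$. This vector depends only on the first $j-1$ digits, and it satisfies $|v_{j,k}|\leq1$ and $|\ip z{v_{j,k}}|\leq|z|_*$.

A \emph{draw at step $j$} selects each index $k$ such that $|\log_2a_k-j|\leq L$ with probability $p_k/(3L)$, and it selects nothing with the remaining probability. Its \emph{value} is $v_{j,k}$ if $k$ is selected, and $0$ if nothing is selected. For fixed $x$, let $v_j$ be the mean of this value and let $C_j$ be its covariance operator. Then
\begin{equation}\label{eq:vC}
|v_j|\leq1,\qquad|\ip z{v_j}|\leq|z|_*,\qquad|C_jz|\leq|z|_* .
\end{equation}
The last inequality holds because, for a unit vector $\phi$, the number $\ip\phi{C_jz}$ is the covariance of two variables bounded by $1$ and by $|z|_*$.

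We use the parameters
\[
\eta=T^{-2/3}\nu^{-2},\qquad \Lambda=T^{1/3}\nu^3,\qquad \delta=\eta\Lambda=T^{-1/3}\nu,\qquad R=\lceil\eta T\rceil,
\]
and we put $\Sigma_j=v_j\otimes v_j+C_j/R$. If $u_j$ is the average of the values of $R$ independent draws at step $j$, then $|u_j|\leq1$ and $\Sigma_j$ is the mean of $u_j\otimes u_j$. In particular $I-\eta\Sigma_j$ is a contraction.

Start with $z_T=0$. For $j=T+1,\dots,2T$, let $\tau_j$ be the point of $[-\delta,\delta]$ nearest to $\eta\ip{z_{j-1}}{v_j}$. Choose $\epsilon_j=\pm1$ with probability $(1\mp\tau_j)/2$, and set
\begin{equation}\label{eq:walk}
d_j=(\epsilon_j+\tau_j)v_j,\qquad z_j=(I-\eta\Sigma_j)z_{j-1}+d_j .
\end{equation}
Let $\mu$ be the resulting distribution of $x$. Nothing in \eqref{eq:walk} depends on the digits beyond $2T$, and in the definition of $\mu$ we take them to be fair. Under $\mu$ the $d_j$ are martingale differences, with $|d_j|\leq2$, and we always have $|z_j|\leq2T$.

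The next lemma is the central estimate. We postpone its proof to Section~\ref{sec:main}.

\begin{lemma}\label{lem:main}
For every unit vector $\phi\in\mathcal H$ and every $n\in(T,2T]$,
\[
\mu\big(|\ip\phi{z_n}|>\Lambda/2\big)\leq T^{-10}.
\]
\end{lemma}

It yields the following discrepancy bound for one stage.

\begin{lemma}\label{lem:stage}
With probability at least $1-1/T$, the digits drawn at stage $\nu$ are such that, whatever the later digits are,
\begin{equation}\label{eq:stage}
\sum_{k:\ i(k)=i,\ a_k<2^n}p_k\big(\mathbf 1_J(\{a_kx\})-|J|\big)=\OO(T^{1/3}\nu^5)
\end{equation}
for all classes $i$, all integers $n\in(T,2T]$ and all intervals $J\subset[0,1)$.
\end{lemma}

\begin{proof}
The total weight is at most $T$. So, at the cost of an error $\OO(1)$, it is enough to treat intervals whose endpoints are multiples of $1/T$. For such an interval take the Selberg polynomials $f^-\leq\mathbf 1_J\leq f^+$ of degree at most $T$, which have integrals $|J|\mp1/(T+1)$; see~\cite[Chapter 1]{Montgomery}. Their Fourier coefficients are at most $2/|h|$ in absolute value for $h\neq0$. Hence, for each class $i$,
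\[
f^\pm(y)-\int_0^1f^\pm=\ip{\psi}{\Phi_i(y)}
\]
with a vector $\psi$ in the $i$-th copy of $\mathbb C^T$ such that $|\psi|\leq4\kappa=\OO(\nu)$.

Apply Lemma~\ref{lem:main}, for all $n$, to the directions of all these vectors $\psi$ and to all $\Phi_i(y)$ with $y$ a multiple of $T^{-3}$. There are $\OO(T^6)$ exceptional events, so with probability at least $1-1/T$ none of them occurs. In that case, for all $n$ and $\psi$,
\[
|z_n|_*\leq\Lambda/2+2T\cdot2\pi T\cdot T^{-3}\leq\Lambda,\qquad \ip\psi{z_n}=\OO(\nu\Lambda).
\]
By \eqref{eq:vC} we then have $\tau_j=\eta\ip{z_{j-1}}{v_j}$ at every step, and \eqref{eq:walk} becomes $z_j=z_{j-1}+\epsilon_jv_j-\eta C_jz_{j-1}/R$. Consequently
\begin{equation}\label{eq:leak}
\Big|z_n-\sum_{T<j\leq n}\epsilon_jv_j\Big|\leq\frac{\eta T\Lambda}R\leq\Lambda .
\end{equation}

We have $|[F_k]_j|\leq2^j/a_k$ and $|[F_k]_j-F_k|\leq2\pi Ta_k2^{-j}$. So the telescoping sum of $\epsilon_jv_{j,k}$ over $|j-\log_2a_k|\leq L$ is within $\OO(T^{-2})$ of $F_k(x)$, and its partial sums have norm at most $2$. The indices $k$ with $|\log_2a_k-n|\leq L$ have total weight $\OO(L)$. It follows that
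\[
\Big|\sum_{a_k<2^n}p_kF_k(x)-3L\sum_{T<j\leq n}\epsilon_jv_j\Big|=\OO(L).
\]
Taking inner products with $\psi$ and using \eqref{eq:leak}, we bound the left side of \eqref{eq:stage}, from above and from below, by $\OO(\nu L\Lambda)=\OO(T^{1/3}\nu^5)$.
\end{proof}

\section{Proof of Lemma~\ref{lem:main}}\label{sec:main}

Fix $\phi$ and $n$. We introduce a random \emph{sample}, independent of $x$, which is used only in the analysis. Mark each step $j\in(T,2T]$ independently with probability $\eta$, and make $R$ independent draws at each marked step. The sample records the marked steps and the selected indices. The values of the draws are functions of $x$, and we let $u_j$ be their average at a marked step $j$. Put
\[
B_j=\begin{cases}I-u_j\otimes u_j&\text{if $j$ is marked,}\\ I&\text{otherwise,}\end{cases}
\]
and define
\[
Z_T=0,\qquad Z_j=B_jZ_{j-1}+d_j .
\]
Each $B_j$ is a symmetric contraction, so $|Z_n|\leq2T$. For fixed $x$, the operators $B_j$ are independent and have means $I-\eta\Sigma_j$. Hence $z_n$ is the average of $Z_n$ over all samples.

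It suffices to prove that, for $x$ chosen according to $\mu$ and an independent sample,
\begin{equation}\label{eq:goal}
\mathbb P\big(|\ip\phi{Z_n}|>\Lambda/4\big)=\OO(T^{-15}).
\end{equation}
Indeed, let $p(x)$ be the conditional probability of this event given $x$. Then $|\ip\phi{z_n}|\leq\Lambda/4+2Tp(x)$, and Markov's inequality gives $\mu(p>1/T)=\OO(T^{-14})$.

\medskip\noindent\emph{The digits that govern the sample.}
By Chernoff's inequality, at most $2\eta T$ steps are marked, except with probability $e^{-\eta T/3}$. Consider such a sample. Let $\xi_1,\dots,\xi_r$ list the numbers $a_k$ selected by the draws, together with the numbers $2^{j-1}$ for the marked steps $j$. Then $r\leq2\eta T(R+1)=\OO(T^{2/3}\nu^{-4})$. Let $\omega$ and $P$ be as in Lemma~\ref{lem:decouple}, so that
\begin{equation}\label{eq:P}
\#P=\OO(T^{2/3}\nu^{-2})=\OO(\delta^{-2}).
\end{equation}

By \eqref{eq:v}, for $|\log_2a_k-j|\leq L$ the vector $v_{j,k}$ is an $\OO(T^4)$-Lipschitz function of $a_kx\in\TT$ and $\{2^{j-1}x\}\in[0,1)$. Multiply it by $\min\{1,T^{30}\|2^{j-1}x\|\}$. The product is an $\OO(T^{30})$-Lipschitz function on $\TT^2$, of norm at most $1$. Using these products in place of the $v_{j,k}$, we obtain contractions $B_j(\theta)$ that are $\OO(T^{30})$-Lipschitz in each coordinate of $\theta\in\TT^r$.

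If $\|2^{j-1}x\|<T^{-30}$, then $30\nu$ consecutive digits starting at index $j$ are equal. This has probability at most $2(2/3)^{30\nu}=\OO(T^{-17})$. Therefore
\begin{equation}\label{eq:smooth}
B_j=B_j(\omega(x))\quad\text{for all $j$}
\end{equation}
outside an event of $\mu$-probability $\OO(T^{-15})$.

We split $Z_j=Z_j'+Z_j''$, where both parts start at $0$ and
\[
Z_j'=B_jZ_{j-1}'+\mathbf 1_{j\in P}\,d_j,\qquad Z_j''=B_jZ_{j-1}''+\mathbf 1_{j\notin P}\,d_j .
\]

\medskip\noindent\emph{The digits in $P$.}
Keep the sample fixed. We bound the full norm of $Z_n'$ by the usual exponential argument for martingales in Hilbert space (compare~\cite{Pinelis}). Let $\Psi(z)=\exp\sqrt{1+T^{-2/3}|z|^2}$. A contraction does not increase $\Psi$, and on the ball of radius $2$ around $z$ the Hessian of $\Psi$ has norm $\OO(T^{-2/3}\Psi(z))$. Now $B_j$ is determined by the first $j-1$ digits, and $d_j$ has conditional mean zero. So Taylor's formula gives
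\[
\E_\mu\big(\Psi(Z_j')\mid\G_{j-1}\big)\leq\big(1+\OO(T^{-2/3})\mathbf 1_{j\in P}\big)\Psi(Z_{j-1}').
\]
By \eqref{eq:P} we get $\E_\mu\Psi(Z_n')=\OO(1)$. Hence
\begin{equation}\label{eq:inP}
|Z_n'|\leq15\,\nu T^{1/3}
\end{equation}
outside an event of $\mu$-probability $\OO(T^{-15})$.

\medskip\noindent\emph{A variance bound.}
Put $G_t=B_{t+1}\cdots B_n\phi$ for $T\leq t\leq n$, with $G_n=\phi$. Then
\[
\ip\phi{Z_n''}=\sum_{T<t\leq n,\ t\notin P}\ip{G_t}{d_t}.
\]
Let $S=\sum_{T<t\leq n}\ip{G_t}{v_t}^2$. To estimate $S$, we fix $x$ and reveal the sample backwards from step $n$. Let $Y_t=\ip{G_t}{u_t}^2$ if $t$ is marked, and $Y_t=0$ otherwise. Since $|u_t|\leq1$, we have
\[
0\leq Y_t\leq|G_t|^2-|G_{t-1}|^2,
\]
so $\sum_tY_t\leq1$. Given the sample at the steps after $t$, the vector $G_t$ is known, and $Y_t$ has mean $\eta\ip{G_t}{\Sigma_tG_t}\geq\eta\ip{G_t}{v_t}^2$. As $e^{-y}\leq1-y/2$ on $[0,1]$, the conditional mean of $\exp(\eta\ip{G_t}{v_t}^2/2-Y_t)$ is at most $1$. Multiplying over $t$, we see that $e^{\eta S/2}$ has mean at most $e$. This is true for each $x$, so
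\begin{equation}\label{eq:S}
\eta S\leq32\nu
\end{equation}
outside an event of joint probability $\OO(T^{-15})$.

\medskip\noindent\emph{The digits outside $P$.}
Fix the sample again. The vector $G_t$ depends on digits beyond $t$, so $\ip\phi{Z_n''}$ is not a sum of martingale differences. This is where we use Lemma~\ref{lem:decouple}.

Define $\mu'$ by the same rule as $\mu$, except that the digits with index in $P$ are fair. The quantities $v_j,\tau_j,d_j,z_j$ remain the same functions of the digits. Then
\[
\frac{d\mu}{d\mu'}=\prod_{t\in P}(1-\tau_t\epsilon_t),\qquad
\E_{\mu'}\Big(\frac{d\mu}{d\mu'}\Big)^2\leq(1+\delta^2)^{\#P}=\OO(1),
\]
by \eqref{eq:P}. The Cauchy--Schwarz inequality gives, for every event $E$,
\begin{equation}\label{eq:change}
\mu(E)=\OO\big(\mu'(E)^{1/2}\big).
\end{equation}

Let $\lambda=\pm\sqrt\eta$. For $\theta\in\TT^r$ put $G_s(\theta)=B_{s+1}(\theta)\cdots B_n(\theta)\phi$, and for $T\leq t\leq n$ define
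\[
f_t(\theta)=\min\Big\{T^{30},\ \exp\sum_{T<s\leq t,\ s\notin P}\big(\lambda\ip{G_s(\theta)}{d_s}-\lambda^2\ip{G_s(\theta)}{v_s}^2\big)\Big\}.
\]
The function $f_t$ is determined by the first $t$ digits. The sum in the exponent is $\OO(T^{32})$-Lipschitz in each coordinate of $\theta$, so $f_t$ satisfies the hypotheses of Lemma~\ref{lem:decouple}.

For $t\in P$ we have $f_t=f_{t-1}$. Let $t\notin P$. Given $\G_{t-1}$, the variable $\epsilon_t+\tau_t$ has mean zero under $\mu'$ and lies in an interval of length $2$. By Hoeffding's lemma and the concavity of $y\mapsto\min\{T^{30},y\}$, for each fixed $\theta$,
\begin{equation}\label{eq:super}
\E_{\mu'}\big(f_t(\theta)\mid\G_{t-1}\big)\leq f_{t-1}(\theta).
\end{equation}
Let $\rho$ be the conditional distribution of $\omega(x)$ under $\mu'$, given $\G_{t-1}$. Once the first $t$ digits are fixed, $f_t$ is a fixed function, and Lemma~\ref{lem:decouple} yields
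\[
\E_{\mu'}\big(f_t(\omega)\mid\G_t\big)\leq\int f_t\,d\rho+\frac1T .
\]
The measure $\rho$ does not depend on the $t$-th digit. Averaging over this digit and using \eqref{eq:super}, we obtain
\[
\E_{\mu'}\big(f_t(\omega)\mid\G_{t-1}\big)\leq\int f_{t-1}\,d\rho+\frac1T=\E_{\mu'}\big(f_{t-1}(\omega)\mid\G_{t-1}\big)+\frac1T .
\]
Since $f_T=1$, it follows that $\E_{\mu'}f_n(\omega)\leq2$. Thus the event $f_n(\omega)=T^{30}$ has $\mu'$-probability at most $2T^{-30}$, and by \eqref{eq:change} it has $\mu$-probability $\OO(T^{-15})$.

Suppose that this event occurs for neither sign of $\lambda$, and that \eqref{eq:smooth} and \eqref{eq:S} hold. Then
\[
\sqrt\eta\,|\ip\phi{Z_n''}|\leq30\log T+\eta S\leq62\nu,
\]
that is, $|\ip\phi{Z_n''}|\leq62\,\nu^2T^{1/3}$. If \eqref{eq:inP} holds as well, then $|\ip\phi{Z_n}|\leq\Lambda/4$, because $\nu$ is large. The exceptional events have total probability $\OO(T^{-15})$. This establishes \eqref{eq:goal}, and with it Lemma~\ref{lem:main}.\qed

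\section{Proof of Theorem~\ref{th:upper}}\label{sec:upper}

Enumerate the sequences in the collection. At stage $\nu$ we use those terms of the first $\nu$ sequences that satisfy \eqref{eq:range}. Consider such a term, belonging to the $s$-th sequence and lying in $[2^t,2^{t+1})$. Let $m$ be the least power of $2$ such that this sequence has at most $m$ terms in each octave below $2^{t+1}$. We give the term the weight $1/(\nu m)$ and the class $(s,m)$. Then each octave has total weight at most $1$, and there are at most $\nu T\leq T^2$ classes.

Choose finitely many initial digits arbitrarily, and run the stages one after another. Lemma~\ref{lem:stage} holds whatever the earlier digits are. By the Borel--Cantelli lemma, almost surely \eqref{eq:stage} holds at all but finitely many stages. Fix such an $x$, and let $(a_k)$ be the $s$-th sequence.

Let $N$ be large, with $2^n\leq a_N<2^{n+1}$, and let $J$ be an interval. We estimate
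\[
\sum_{k\leq N}\big(\mathbf 1_J(\{a_kx\})-|J|\big).
\]
The terms with $a_k\geq2^n$ contribute at most $M_N$. Finitely many initial terms contribute an amount that is bounded independently of $N$ and $J$. Each remaining term lies in $[2^T,2^{2T})$, for a stage $\nu\geq s$ with $T<n$ at which \eqref{eq:stage} holds.

In such a range, the terms that violate \eqref{eq:range} lie in $\OO(\nu)$ octaves and contribute $\OO(\nu M_N)$. The others belong to classes $(s,m)$ with $m\leq2M_N$. By \eqref{eq:stage}, applied with $\min\{n,2T\}$, the class $(s,m)$ contributes $\OO(\nu m\cdot T^{1/3}\nu^5)$. Both $m$ and $T$ run through powers of $2$, so the total is
\[
\OO\big(M_N\,n^{1/3}(\log n)^6\big).
\]
This is the bound in the theorem.

The bias $\tau_j$ tends to $0$ uniformly as $j\to\infty$. So the distribution of $x$ gives mass at most $2^{-n+o(n)}$ to each binary interval of length $2^{-n}$. By the mass distribution principle, every set of full measure has Hausdorff dimension~$1$.\qed

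\subsection{Computational complexity}

The sample of Section~\ref{sec:main} plays no part in the construction. To draw one digit it is enough to know $z_{j-1}$ and the vectors $v_{j,k}$ with $|\log_2a_k-j|\leq L$. Each of these has at most $T$ non-zero coordinates, given in closed form by \eqref{eq:v}, and the update \eqref{eq:walk} is computed from
\[
\Sigma_jz=\Big(1-\frac1R\Big)\ip z{v_j}v_j+\frac1{3LR}\sum_{|\log_2a_k-j|\leq L}p_k\ip z{v_{j,k}}v_{j,k}.
\]
Count arithmetic operations on reals, evaluations of elementary functions and tosses of a biased coin as single operations. The cost of a stage is then polynomial in $T$ and in the number of terms it uses. For finitely many regular sequences whose terms are given, and also for the collection of all $(b^k)_{k\geq1}$ with integer $b\geq2$, the first $n$ digits of $x$ therefore take polynomially many operations in $n$. The algorithm is randomized, and its output satisfies Theorem~\ref{th:upper} with probability~$1$.

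\section{Proofs of Theorems~\ref{th:lower} and~\ref{th:barrier}}

If $x$ is rational and the $a_k$ are integers, then $\{a_kx\}$ takes finitely many values and the discrepancy is bounded away from $0$. So we may assume that $x$ is irrational. Let $q$ be a large denominator of a convergent of $x$, and choose $s$ with $2\cdot9^s\leq q<18\cdot9^s$. Every point of $\TT$ is within $3/(2q)$ of one of $x,2x,\dots,qx$. Hence, for infinitely many $s$, there is an integer $g$ with
\begin{equation}\label{eq:g}
1\leq g\leq18\cdot9^s,\qquad\|gx-1/4\|\leq9^{-s}.
\end{equation}
Our sequences contain a finite configuration for each possible pair $(s,g)$, and this configuration forces a large discrepancy whenever \eqref{eq:g} holds.

For a finite multiset $\mathcal V$ of integers write $\widehat{\mathcal V}(y)=\sum_{v\in\mathcal V}e(vy)$. Let $s\geq4$, and let $\mathcal U$ be the set of the $2^s$ subset sums of $1,3,\dots,3^{s-1}$. Thus $\widehat{\mathcal U}(y)=\prod_{0\leq i<s}(1+e(3^iy))$. If $\|y-1/4\|\leq9^{-s}$, then each $3^iy$ is within $3^{-s-1}$ of $\pm1/4$ modulo one, and so
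\begin{equation}\label{eq:filter}
|\widehat{\mathcal U}(y)|\geq1,\qquad|\widehat{\mathcal U}(4y)|\geq1,\qquad|\widehat{\mathcal U}(2y)|\leq(5\cdot3^{-s})^s\leq2^{-s^2}.
\end{equation}

Let $g,b,\ell,w$ be positive integers and let $\mathcal V$ be a finite multiset of non-negative integers. Let $q_1$ be a power of $2$ such that $q_1\geq4(g3^s+v)$ for all $v\in\mathcal V\cup\{0\}$, and put $q_i=8^{i-1}q_1$ for $1\leq i\leq b\ell$. Divide these indices $i$ into $b$ blocks of $\ell$ consecutive ones. The \emph{configuration} with these parameters consists, for each $i$, of the following integers:
\begin{itemize}
\item[(I)] $q_i+2gu+v$, for $u\in\mathcal U$ and $v\in\mathcal V$;
\item[(II)] $2q_i-2q_j+gu$, for $u\in\mathcal U$ and $j<i$ in the block of $i$, each taken $w$ times.
\end{itemize}
The integers of kind (I) lie in $[q_i,\frac54q_i]$ and those of kind (II) lie in $[\frac74q_i,\frac94q_i]$. So the blocks follow one another in increasing order. The configuration fits into $3b\ell$ consecutive octaves, and each of them contains at most $2^s(\#\mathcal V+w\ell)$ of its terms.

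\begin{lemma}\label{lem:config}
Suppose that a configuration has at most $2^{s^2}$ terms, and that they form a run of consecutive terms of $(a_k)$. If $\|gx-1/4\|\leq9^{-s}$, then there is an index $N$, in the run or immediately before it, such that
\[
8\pi ND_N((a_kx))\geq\min\Big\{|\widehat{\mathcal V}(2x)|\sqrt{\ell/2},\ \frac{wb\ell}4\Big\}-1 .
\]
\end{lemma}

\begin{proof}
Put $y=gx$ and $\zeta_i=e(2q_ix)$. For each block let
\[
X=\sum_i\zeta_i,\qquad Y=\sum_{j<i}\zeta_i\overline{\zeta_j},
\]
with indices in the block. Then $2\operatorname{Re}Y=|X|^2-\ell$. Let $W_h$ be the sum of $e(hax)$ over the terms $a$ of the block.

The contribution of kind (I) to $W_1$, and that of kind (II) to $W_2$, both have the factor $\widehat{\mathcal U}(2y)$. By \eqref{eq:filter}, these contributions add up to at most $1$ in absolute value, over all blocks together. Apart from them,
\[
W_1\ \text{ equals }\ w\,\widehat{\mathcal U}(y)\,Y\qquad\text{and}\qquad W_2\ \text{ equals }\ \widehat{\mathcal U}(4y)\,\widehat{\mathcal V}(2x)\,X .
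\]
If $|X|^2\geq\ell/2$ for some block, then $|W_2|\geq|\widehat{\mathcal V}(2x)|\sqrt{\ell/2}-1$ for that block. Otherwise $\operatorname{Re}Y\leq-\ell/4$ for every block, and the sum of $W_1$ over all blocks has absolute value at least $wb\ell/4-1$.

In both cases the large sum is a difference of two sums $\sum_{k\leq N}e(ha_kx)$ with $h\leq2$. By Koksma's inequality, each of these is at most $4\pi ND_N((a_kx))$ in absolute value.
\end{proof}

Both sequences are assembled in the same way. Given $\alpha>0$, put
\[
n=n_s=2^{\lfloor s^2/(2+2\alpha)\rfloor}.
\]
Then $n_{s+1}/n_s\to\infty$ and $s=\OO(\sqrt{\log n})$; implied constants may now depend on $\alpha$. For each large $s$ we shall place some configurations in $[2^n,2^{2n})$, in disjoint ranges of octaves, with at most $2n^\alpha$ terms in any octave. They have at most $2n^{1+\alpha}\leq2^{s^2}$ terms in all. In every other octave $[2^t,2^{t+1})$ with $t$ large we put $\lceil t^\alpha\rceil$ distinct integers.

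For large $t$, the interval $[t/8,t]$ meets at most one range $[n_s,2n_s)$, and the part of it inside that range has length at most $t/2$. So the resulting sequence is regular of type $\alpha$. An index $N$ supplied by Lemma~\ref{lem:config} satisfies
\begin{equation}\label{eq:size}
N\asymp n^{1+\alpha},\qquad\log a_N\asymp n .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{th:lower}]
Set
\[
m=\lfloor2^{-s}n^\alpha\rfloor,\qquad b=\big\lfloor\min\{m^{1/2},(10^{-s}n)^{1/3}\}\big\rfloor,\qquad\ell=b^2,\qquad w=\lfloor m/\ell\rfloor,
\]
and let $\mathcal V$ consist of $m$ copies of $0$. Use one configuration for each $g\leq18\cdot9^s$. Together they need $54\cdot9^sb^3\leq n$ octaves when $s$ is large, and each octave contains at most $2^s\cdot2m\leq2n^\alpha$ terms. The condition on $q_1$ holds because $q_1\geq2^n$.

We have $\widehat{\mathcal V}(2x)=m$ and $w\ell\geq m/2$. So, for each large $s$ that admits a solution of \eqref{eq:g}, Lemma~\ref{lem:config} gives an index $N$ with
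\[
8\pi ND_N((a_kx))\geq\frac{mb}8-1\geq n^{\alpha+\min\{\alpha/2,\,1/3\}}e^{-\OO(s)}.
\]
By \eqref{eq:size}, this is the required bound.

Finally, replacing $a_k$ by $a_k-2^{-k}$ makes the sequence strictly increasing. It changes the first two Weyl sums by $\OO(|x|)$, and for rational $x$ the sequence $(\{a_kx\})$ still has only finitely many limit points. So the theorem also holds for a strictly increasing sequence of reals.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:barrier}]
Take $\alpha=1$ and $b=w=1$, and let $\ell$ be the largest power of $2$ not exceeding $10^{-s}n$. The two Rudin--Shapiro polynomials of length $\ell$ have coefficients $\pm1$, and their squared moduli add up to $2\ell$ everywhere on the unit circle~\cite{Rudin}. Split each of them according to the signs of its coefficients. This gives four subsets of $\{0,\dots,\ell-1\}$. Multiply their elements by $100^s$, and call the resulting sets $\mathcal V_1,\dots,\mathcal V_4$. For every real $y$,
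\[
\max_{1\leq i\leq4}|\widehat{\mathcal V_i}(y)|\geq\sqrt\ell/2 .
\]

Use one configuration for each $g\leq18\cdot9^s$ and each of these four sets. Together they need $216\cdot9^s\ell\leq n$ octaves when $s$ is large, and each octave contains at most $2^{s+1}\ell\leq n$ terms. The condition on $q_1$ again follows from $q_1\geq2^n$. The integers of kind (I) are distinct because $2gu<100^s$. Those of kind (II) are distinct because $gu<q_1$. Hence the sequence is strictly increasing.

For each large $s$ that admits a solution of \eqref{eq:g}, apply Lemma~\ref{lem:config} with a set $\mathcal V_i$ such that $|\widehat{\mathcal V_i}(2x)|\geq\sqrt\ell/2$. We obtain an index $N$ with
\[
8\pi ND_N((a_kx))\geq\frac\ell4-1\geq n\,e^{-\OO(s)}.
\]
By \eqref{eq:size} we have $n\asymp\sqrt N$ and $s=\OO(\sqrt{\log N})$, which proves the theorem.
\end{proof}

\end{document}
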